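\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\tg}{\tilde{\mathfrak{g}}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sB}{\mathsf{B}}
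\newcommand{\one}{\mathbf{1}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\ot}{\otimes}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\SB}{\mathrm{SBim}}
\newcommand{\Ho}{\mathrm{Ho}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\FH}{\mathrm{FHilb}}
\newcommand{\FT}{\mathrm{FT}}
\newcommand{\HHH}{\mathrm{HHH}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\RG}{\mathrm{R}\Gamma}

\title{Stable matrix factorizations are complexes of Soergel bimodules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Oblomkov and Rozansky that their category of stable matrix factorizations is equivalent to the homotopy category of Soergel bimodules. The equivalence is monoidal, is defined over $\ZZ$ and over every field, and extends to singular Soergel bimodules. Hence the comparison of algebraic and geometric triply graded homology holds integrally and for colored links. We also show that the flag Hilbert scheme conjecture of Gorsky, Negu\c{t} and Rasmussen is false as stated for every $n\ge 2$, and we prove a corrected version.
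\end{abstract}

\maketitle

\section{Introduction}

In this paper we identify the category $\MF_n^{\st}$ of stable matrix factorizations with the bounded homotopy category of Soergel bimodules. This identification is Conjecture~7.3.1 of Oblomkov and Rozansky \cite{OR20}. Our coefficient ring $\kk$ is $\ZZ$ or an arbitrary field.

\begin{theorem}\label{thm:main}
For any $n$ there is an equivalence of monoidal triangulated categories
\[\Psi\colon \Ho(\SB_n)\xrightarrow{\ \sim\ }\MF_n^{\st}.\]
\end{theorem}

The main theorem of \cite{OR20} is the isomorphism $\HHH_{\mathrm{alg}}(\beta)\cong\HHH_{\mathrm{geo}}(\beta)$ for an uncolored braid $\beta$ and $\kk=\CC$. Theorem~\ref{thm:cat} below, which contains Theorem~\ref{thm:main}, strengthens it as follows.

\begin{corollary}
The algebraic and geometric triply graded homologies agree over $\kk$ for every bounded complex of singular Soergel bimodules, functorially in the complex.
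\end{corollary}

Gorsky, Negu\c{t} and Rasmussen \cite[Conjecture 1.1]{GNR} predicted a monoidal and fully faithful functor $\iota^*$ from sheaves on the dg flag Hilbert scheme $\FH_n^{\mathrm{dg}}$ to $\Ho(\SB_n)$. It should send the determinant of the tautological bundle $T_k$ to the full twist $\FT_k$ on the first $k$ strands, and its adjoint should compute link homology. We show that no such functor exists. The predicted formulas do hold once $\FH_n^{\mathrm{dg}}$ is replaced by a smooth ambient scheme $M$, defined in Section~\ref{sec:defMF}. Here $\MF(M,0)$ is the category of equivariant two-periodic complexes on $M$.

\begin{theorem}\label{thm:GNR}
\leavevmode
\begin{enumerate}
\item There is a monoidal functor $\iota^*\colon \MF(M,0)\to\Ho(\SB_n)$ with a right adjoint $\iota_*$. The values of $\iota_*$ are supported on $\FH_n\subset M$, and
\begin{gather*}
\iota^*(\det T_k)\cong\FT_k,\qquad \iota_*(\iota^*E\ot C)\cong E\ot\iota_*C,\\
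\HHH^k(C)\cong q^{-2k}H^*(M,\iota_*C\ot\Lambda^kT_n^\vee).
\end{gather*}
\item If $\kk$ is a field of characteristic zero, then $\iota_*$ sends the unit object to $\cO_{\FH_n^{\mathrm{dg}}}$.
\item Let $n\ge2$. No full, exact, monoidal functor from a symmetric monoidal triangulated category to $\Ho(\SB_n)$ has $\FT_2$ in its essential image.
\end{enumerate}
\end{theorem}

In part (3), as in \cite{GNR}, categories are graded and functors respect the gradings. Thus a homogeneous polynomial counts as an endomorphism of the unit.

\subsection{Soergel bimodules and link homology}
Let $R=\kk[y_1,\dots,y_n]$ with $\deg y_i=2$, and let $q$ denote the shift that raises degrees by one. A subset $I\subset\{1,\dots,n-1\}$ determines a parabolic subgroup $S_I\subset S_n$ with ring of invariants $R^I$. For $I\subset J$ we regard $R^I$ both as an $(R^I,R^J)$-bimodule and as an $(R^J,R^I)$-bimodule. Tensor products, shifts, finite sums and summands of these bimodules form the categories $\SB_{IJ}$ of singular Soergel $(R^I,R^J)$-bimodules. The category $\SB_n=\SB_{\emptyset\emptyset}$ is generated by the bimodules $B_i=R\ot_{R^i}R$; this is reproved in Section~\ref{sec:webs}.

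For $C\in\Ho(\SB_{II})$ we put
\[\HHH^k(C)=H^*\bigl(\Ext^k_{R^I\ot R^I}(R^I,C^\bullet)\bigr),\]
where $\Ext^k$ is applied termwise. The Rouquier complexes \cite{Rou} of the braid generators are
\[\Phi_R(\sigma_i)=q^{-1}[B_i\to R],\qquad \Phi_R(\sigma_i^{-1})=q^{-1}[q^2R\to B_i].\]
Here $B_i$ is in homological degree zero, the first map is multiplication, and the second sends $1$ to $1\ot y_{i+1}-y_i\ot1$. These complexes are mutually inverse and satisfy the braid relations, also over $\ZZ$ \cite{Kr}. Up to regrading, $\HHH(\Phi_R(\beta))$ is the Khovanov--Rozansky homology of the closure of $\beta$ \cite{Kh}. The complexes attached to colored braids give colored homology \cite{MSV,WW}.

\subsection{Stable matrix factorizations}\label{sec:defMF}
Let $V=\kk^n$, $G=\mathrm{GL}_n$ and $\fg=\mathfrak{gl}_n$. A flag $F\in\Fl_I$ is a chain of quotients $T_j$ of $V$ of ranks $j\notin I$. Let $\tg_I$ be the space of pairs $(F,Y)$ such that $Y\in\fg$ preserves $F$. Characteristic polynomials define a map $\tg_I\to\operatorname{Spec}R^I$. We omit the index $\emptyset$. For a full flag we write $\fn\subset\fb$ for its nilpotent and Borel subalgebras, and we put $L_j=\ker(T_j\to T_{j-1})$. The operator $Y$ acts on $L_j$ by $y_j$.

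A triple $(X,Y,v)\in\fg\times\fg\times V$ is \emph{stable} if $v$ generates $V$ under $X$ and $Y$. Put
\[\cX_{I_0\dots I_m}=(\fg\times\tg_{I_0}\times\dots\times\tg_{I_m}\times V)^{\st}/G,\]
where all the triples $(X,Y_j,v)$ are required to be stable. We write $M=\cX_\emptyset$, and we write $\cV$ for the bundle induced by $V$. The $(q,t)$-degrees of $Y_j$, $X$ and $v$ are $(2,0)$, $(-2,2)$ and $(0,0)$. Define
\[\MF_{IJ}=\MF(\cX_{IJ},W),\qquad W=\operatorname{Tr}\bigl(X(Y_0-Y_1)\bigr),\qquad \MF_n^{\st}=\MF_{\emptyset\emptyset}.\]

This is the definition in the introduction of \cite{OR20}, with three conventions fixed. We work on the quotient scheme instead of using Chevalley--Eilenberg models. We identify the parity of a factorization with its $t$-degree modulo $2$. Finally, we include direct summands, which for $\MF_n^{\st}$ over $\CC$ turns out to add no objects.

\subsection{The equivalence}
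Restriction to $X=0$ defines the functor $\sB$ of \cite{OR20}, from factorizations to complexes of bimodules. It is recalled in Section~\ref{sec:B}. The factorization $\Phi(\beta)$ of a braid $\beta$ is recalled in Section~\ref{sec:Rou}.

\begin{theorem}\label{thm:cat}
There are exact equivalences $\Psi\colon\Ho(\SB_{IJ})\to\MF_{IJ}$ with the following properties.
\begin{enumerate}
\item They carry tensor product to convolution, compatibly with associativity and units.
\item On the image of $\SB_{IJ}$, the inverse of $\Psi$ is $\sB$.
\item $\Psi(\Phi_R(\beta))\cong\Phi(\beta)$ for every braid $\beta$.
\item Let $\one_I\in\MF_{II}$ be the unit. Naturally in $C\in\Ho(\SB_{II})$,
\[\HHH^k(C)\cong q^{-2k}\Hom^*\bigl(\one_I,\Psi(C)\ot\Lambda^k\cV^\vee\bigr).\]
\end{enumerate}
\end{theorem}

The proof has three steps. First, the Koszul complex of the section $Xv$ of $\cV$ turns morphisms of factorizations into derived morphisms of bimodules. Second, for the factorizations that correspond to Bott--Samelson bimodules, each term of this complex contributes in a single degree. These two facts give full faithfulness and part (4). Third, the image of $\Psi$ is stable under tensoring with an ample line bundle, and induction on Bruhat strata shows that the image is everything.

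\subsection{Previous work}
The closest work is \cite{OR20}. It shows over $\CC$ that $\sB$ is monoidal and is fully faithful on an additive subcategory of $\MF_n^{\st}$, and it deduces the comparison of link homologies. An earlier form of the conjecture is in \cite{OR18}, together with functors between factorizations and sheaves on the free flag Hilbert scheme. The relation between line bundles and Jucys--Murphy braids is due to \cite{OR17}. We use the constructions of these papers, but we prove the statements about them that we need.

Ho and Li \cite{HL} relate the categorical trace of $\Ho(\SB_n)$ to two-periodic sheaves on $\mathrm{Hilb}_n(\CC^2)$, and they record the statement of Theorem~\ref{thm:main} as open. Bezrukavnikov and Tolmachov \cite{BT} represent total Hochschild cohomology by one object of the Hecke category, filtered by objects that represent the individual groups. Our Koszul complex is a coherent counterpart of their object.

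Several tools are borrowed. The tower of projective bundles in Section~\ref{sec:tower} is a variant of those in \cite{GNR,OR16}. The induction on words follows the strategy of Wu \cite{Wu}, which is also used in \cite{OR20}. The crossing kernels are those of Bezrukavnikov and Riche \cite{BR}.

\subsection{The structure of the paper}
Section~\ref{sec:prelim} contains the preliminaries. In Section~\ref{sec:B} we study $\sB$ and the Koszul complex. In Section~\ref{sec:MOY} we prove the MOY relations, and in Section~\ref{sec:pure} the vanishing theorem. Theorem~\ref{thm:cat} is proved in Section~\ref{sec:equiv}, and Theorem~\ref{thm:GNR} in Section~\ref{sec:app}.

\section{Preliminaries on matrix factorizations}\label{sec:prelim}

\subsection{Graded factorizations}
Let $Z$ be a smooth quasi-projective $\kk$-scheme with an action of $\mathbb{G}_m^2$ and an equivariant ample line bundle $L$. We call the weights $(q,t)$-degrees, and we assume that functions on invariant open sets have even $t$-degrees. Let $W$ be a function of degree $(0,2)$.

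A \emph{factorization} is an equivariant quasi-coherent sheaf with an endomorphism $d$ of degree $(0,1)$ such that $d^2=W$. The $t$-degree serves as the cohomological degree. In particular the shift $[2]$ is the twist by a character. Let $\mathrm{D}(Z,W)$ be the quotient of the homotopy category of factorizations by the totalizations of short exact sequences. Let $\MF(Z,W)$ be the subcategory generated by coherent factorizations. Here and below, triangulated categories are generated by $q$-shifts, cones and summands.

We write $\Hom^m(\cF,\cG)=\bigoplus_l\Hom(q^l\cF,\cG[m])$. The symbol $\doteq$ denotes an isomorphism up to a power of $q$; it never hides a cohomological shift.

We use the following standard facts \cite{EP,BFK}. Their proofs for Noetherian schemes in \cite{EP} respect the grading when affine covers and resolutions are chosen equivariantly.
\begin{enumerate}
\item[(F1)] There are derived functors $f^*$, $f_*$, $\ot$ and $\mathcal{H}om$, which satisfy the projection formula and Tor-independent base change. They are computed by finite flat resolutions and \v{C}ech complexes. For projective $f$, the functor $f_*$ preserves coherence and has right adjoint $f^!=f^*\ot\omega_f[\dim f]$.
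\item[(F2)] Every object of $\MF(Z,W)$ vanishes off the critical locus of $W$.
\item[(F3)] Let $Z'\subset Z$ be closed and invariant, and let $\MF_{Z'}$ consist of the objects that vanish off $Z'$. Then $\MF(Z,W)/\MF_{Z'}\to\MF(Z\setminus Z',W)$ is fully faithful, and $\MF_{Z'}$ is generated by coherent factorizations on $Z'$.
\end{enumerate}
If $Z'$ is smooth and $W|_{Z'}=0$, it follows that $\MF_{Z'}$ is generated by the sheaves $\cO_{Z'}\ot L^m$, $m\in\ZZ$. Indeed, a factorization on $Z'$ is an extension of two sheaves with $d=0$, and the twists of $L^m$ generate the equivariant derived category of $Z'$.

\subsection{Complexes as factorizations}\label{sec:cx}
Let $(P_\bullet,\delta)$ be a bounded complex of equivariant sheaves, with maps $\epsilon\colon P_j\to P_{j+1}$ such that $\delta\epsilon+\epsilon\delta=W$ and $\epsilon^2=0$. In other words, $P$ is a dg module over the Koszul algebra $\cO[\epsilon]$ of $W$. Then $(\bigoplus P_j[j],\delta+\epsilon)$ is a factorization. Its subobjects $P_{>j}\oplus\ker(\delta|P_j)$ form a finite filtration whose quotients are isomorphic in $\mathrm{D}(Z,W)$ to $H_j(P)[j]$. In particular, a quasi-isomorphism of such modules induces an isomorphism of factorizations.

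For example, let $s$ be a section of a bundle $E$ of $t$-degree $0$, and let $s'$ be a section of $E^\vee$ of $t$-degree $2$ with $\langle s,s'\rangle=W$. The Koszul factorization $\Kos(s,s')=(\bigoplus\Lambda^jE^\vee[j],\ \iota_s+s'\wedge)$ satisfies
\begin{equation}\label{eq:kos}
\Kos(s,s')\cong\cO_{s=0},\qquad \Kos(s,s')\doteq\cO_{s'=0}\ot\det E^\vee[\operatorname{rk}E].
\end{equation}
The first formula holds if $s$ is regular, and the second if $s'$ is regular.

\begin{lemma}\label{lem:ext}
Let $\cF,\cG$ be coherent sheaves killed by $W$, viewed as factorizations with $d=0$. Then $\RHom(\cF,\cG)$ has a finite filtration with quotients $\RG(Z,\mathcal{E}xt^j_{\cO_Z}(\cF,\cG))[-j]$.
\end{lemma}
\begin{proof}
Resolve $\cF$ over $\cO[\epsilon]$ by a module whose terms are vector bundles. Divide it by $P_{>N}\oplus\delta P_{N+1}$ for some $N\ge\dim Z$. The result is a bounded locally free resolution $P$ with an action of $\epsilon$. Now apply the filtration above to $\mathcal{H}om(P,\cG)$, which has potential zero.
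\end{proof}

We combine this with a standard Koszul computation. Suppose that smooth subschemes $Z_1,Z_2\subset Z$ have smooth intersection $Z_{12}$, of codimension $c$ in $Z_2$. Then
\begin{equation}\label{eq:clean}
\mathcal{E}xt^{c+j}(\cO_{Z_1},\cO_{Z_2})=\det N_{Z_{12}/Z_2}\ot\Lambda^j\bigl(TZ/(TZ_1+TZ_2)\bigr),\qquad j\in\ZZ.
\end{equation}

\subsection{Convolution and webs}
The quotient $(\fg\times\fg\times V)^{\st}/G$ is a smooth scheme on which $\det\cV$ is ample. Indeed, it is covered by the affine open sets on which $n$ given words in $X,Y$, applied to $v$, form a basis. Each $\cX_{I_0\dots I_m}$ is smooth, and is quasi-affine over a product of flag bundles over this quotient. So some monomial in the determinants of the tautological bundles is ample on it.

The projections that forget a pair $(F_j,Y_j)$ are flat. Convolution is defined on the categories $\mathrm{D}(\cX_{IJ},W)$ by
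\[\cF\star\cG=p_{02*}(p_{01}^*\cF\ot p_{12}^*\cG).\]
Its unit is $\one_I=\Delta_*\cO$, where $\Delta\colon\cX_I\to\cX_{II}$ is the diagonal.

For $I\subset J$ let $\pi\colon\tg_I\to\tg_J$ be the projection. The structure sheaf of its graph defines objects $\cE_{IJ}\in\MF_{IJ}$ and $\cE_{JI}\in\MF_{JI}$. Left convolution with them is $\pi^*$ and $\pi_*$ respectively. A \emph{web} is a convolution of such objects. We put
\[\cC_I=\cE_{\emptyset I}\star\cE_{I\emptyset}=(\pi\times\pi)^*\one_I,\qquad \cC_\bi=\cC_{i_1}\star\dots\star\cC_{i_r}\quad\text{for a word }\bi=(i_1,\dots,i_r).\]

\begin{lemma}\label{lem:push}
We have $\omega_\pi\doteq\cO$, and $R^I\ot_{R^J}\cO_{\tg_J}\to \mathrm{R}\pi_*\cO_{\tg_I}$ is an isomorphism.
\end{lemma}
\begin{proof}
The tangent bundle of $\tg_I$ is an extension of $\fg/\fp$ by $\fp$, where $\fp$ is the stabilizer of the flag. So it has rank $n^2$ and its determinant is $\doteq\cO$. This gives the first claim.

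For the second, suppose first that $\pi$ forgets a line in a subquotient $E$ of rank $m$. Then $\tg_I$ is the zero scheme of the regular section $Y-y\colon\cO(-1)\to E$ on $\mathbb{P}(E)\times\mathbb{A}^1$. Push the Koszul resolution forward to $\tg_J\times\mathbb{A}^1$. Only its two extreme terms survive, in degrees $0$ and $-1$. Thus $\mathrm{R}^{>0}\pi_*\cO=0$, and $\cO[y]/\det(y-Y|_E)\to\pi_*\cO$ is onto. This map is an isomorphism where the eigenvalues are distinct, and its source is a vector bundle, so it is injective.

Iteration proves the lemma for $I=\emptyset$. The general case follows from the cases $\emptyset\subset I$ and $\emptyset\subset J$, because $R$ is free over $R^I$.
\end{proof}

Consequently $\cE_{JI}\star\cE_{IJ}$ is a nonzero sum of $q$-shifts of $\one_J$, and $\pi^*,\pi_*$ are biadjoint up to $q$-shifts. If $\cF\in\MF_{IJ}$ is a web and $\cF^\dagger$ is the same web read backwards, then for any $\cG\in\MF_{IJ}$
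\begin{equation}\label{eq:adj}
\Hom^m(\cF,\cG\ot\Lambda^k\cV^\vee)\doteq\Hom^m\bigl(\one_J,(\cF^\dagger\star\cG)\ot\Lambda^k\cV^\vee\bigr).
\end{equation}

\section{The functor to bimodules}\label{sec:B}

\subsection{The cyclic locus}
Let $U\subset\cX_{IJ}$ be the open set on which $v$ is cyclic for $Y_0$ and also for $Y_1$. Let $z^n+c_1z^{n-1}+\dots+c_n$ be the characteristic polynomial of $Y_0$. We remove the $G$-action on $U$ by using the basis
\[e_1=v,\qquad e_{i+1}=Y_0e_i+c_iv.\]
In this basis the first row of $Y_0$ is $(-c_1,\dots,-c_n)$, and its other rows are constant. Let $A$ be the matrix formed by rows $2,\dots,n$ of $Y_0-Y_1$.

\begin{lemma}\label{lem:U}
We have $U=\operatorname{Spec}(R^I\ot R^J)\times O\times\fg$. Here $O$ is an affine neighborhood of $0$ in $\mathbb{A}^{n(n-1)}$ with coordinate $A$, and $\fg$ has coordinate $X$.
\end{lemma}
\begin{proof}
This is the pole placement argument of linear control theory. Changing the first row of $Y_1$ means adding $v\ot\varphi$ with $\varphi\in V^\vee$. This does not change $\det(v,Y_1v,\dots,Y_1^{n-1}v)$. So this determinant is a function of $A$, and $O$ is its nonvanishing locus.

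Let $e_i'$ be the basis constructed as above from $Y_1$. Adding $v\ot\varphi$ subtracts $\varphi(e_i')$ from the $i$-th coefficient of the characteristic polynomial of $Y_1$. Hence $Y_1$ is freely determined by $A\in O$ and its characteristic polynomial.

Finally, over any ring, an invariant flag in a cyclic module is the same as a factorization of the characteristic polynomial into monic factors of the prescribed degrees. These factorizations are parametrized by $\operatorname{Spec}R^I$ and $\operatorname{Spec}R^J$.
\end{proof}

The locus $X=0$ lies in $U$. It is affine, and its functions have $t$-degree zero. Thus
\[\sB(\cF)=\Gamma(\cF|_{X=0})\]
is an object of the derived category of graded $(R^I,R^J)$-bimodules. The locus $X=0$ in $\cX_{IJK}$ is the fibre product of the corresponding loci in $\cX_{IJ}$ and $\cX_{JK}$ over $\operatorname{Spec}R^J$, and both are flat over $R^J$. Base change therefore gives associative isomorphisms
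\[\sB(\cF\star\cG)\cong\sB(\cF)\ot^{\mathrm{L}}_{R^J}\sB(\cG).\]
For $I\subset J$, the graph of $\pi$ meets $X=0$ transversally in $\operatorname{Spec}R^I$. So $\sB(\cE_{IJ})$ and $\sB(\cE_{JI})$ are the generating bimodules $R^I$.

\subsection{The Koszul complex of $Xv$}
Consider the factorization of zero
\[\cK=\Bigl(\bigoplus_kq^{-2k}\Lambda^k\cV^\vee[-k],\ \iota_{Xv}\Bigr).\]
The shift is $[-k]$ because $Xv$ has $t$-degree $2$.

\begin{proposition}\label{prop:K}
For $\cF,\cG\in\MF_{IJ}$ there is a natural isomorphism
\[\Hom^m(\cF,\cG\ot\cK)\cong\Ext^m_{R^I\ot R^J}(\sB\cF,\sB\cG).\]
It identifies the map induced by $\cO\to\cK$ with the map induced by $\sB$.
\end{proposition}
\begin{proof}
Differentiating $W$ with respect to $X$ shows that $Y_0=Y_1$ on the critical locus. Differentiating along the conjugation of $(F_0,Y_0)$ shows that $[X,Y_0]=0$ there. If also $Xv=0$, then $X$ kills every word applied to $v$, so $X=0$. Thus $\cG\ot\cK$ is supported on a closed set contained in $U$, and we may compute on $U$.

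On $U$, the complex $\cK$ resolves the structure sheaf of the subscheme $U'$ where the first column of $X$ vanishes. So the left side is $\Hom^m(\cF|_{U'},\cG|_{U'})$. Let $X'$ consist of the remaining columns. By Lemma~\ref{lem:U},
\[U'=\operatorname{Spec}(R^I\ot R^J)\times O\times\mathbb{A}^{n(n-1)},\qquad W|_{U'}=\operatorname{Tr}(X'A).\]

It remains to see that the functor $\Gamma((-)|_{X'=0})$ is fully faithful on $\MF(U',W)$. This is Kn\"orrer periodicity. By (F2) and (F3), the category is generated by $\cO_{A=X'=0}$, hence by $\cO_{A=0}\cong\Kos(A,X')$. The endomorphism complex of this object is the Koszul complex of $X'$ on $\{A=0\}$. Its cohomology is $R^I\ot R^J$, generated by the identity. The functor is linear over $R^I\ot R^J$ and sends $\cO_{A=0}$ to $R^I\ot R^J$, which proves the claim.
\end{proof}

\begin{corollary}\label{cor:K}
Suppose that $\Hom^m(\cF,\cG\ot\Lambda^k\cV^\vee)=0$ for all $k$ and all $m\ne0$. Then there are isomorphisms
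\[q^{-2k}\Hom^0(\cF,\cG\ot\Lambda^k\cV^\vee)\cong\Ext^k_{R^I\ot R^J}(\sB\cF,\sB\cG),\]
natural in such pairs $\cF,\cG$. For $k=0$ the isomorphism is induced by $\sB$.
\end{corollary}
\begin{proof}
Filter $\cK$ by exterior degree. The $k$-th quotient contributes only in cohomological degree $k$. The differentials of the spectral sequence lower $k$ and raise the cohomological degree, so they vanish.
\end{proof}

\section{MOY relations}\label{sec:MOY}

The goal of this section is the following statement.

\begin{proposition}\label{prop:MOY}
\leavevmode
\begin{enumerate}
\item If $I\subset J$, then $\cC_I\star\cC_J$ and $\cC_J\star\cC_I$ are sums of $q$-shifts of $\cC_J$.
\item If $|i-j|>1$, then $\cC_i\star\cC_j\cong\cC_{\{i,j\}}\cong\cC_j\star\cC_i$.
\item If $|i-j|=1$, then $\cC_i\star\cC_j\star\cC_i\cong\cC_{\{i,j\}}\oplus q^2\cC_i$.
\end{enumerate}
\end{proposition}

Part (1) follows from Lemma~\ref{lem:push}, since $\cE_{\emptyset J}=\cE_{\emptyset I}\star\cE_{IJ}$ and $\cE_{J\emptyset}=\cE_{JI}\star\cE_{I\emptyset}$.

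\subsection{Koszul presentations}
Let $\Omega\subset\Fl\times\Fl$ be a smooth, locally closed, $G$-stable subscheme, and let $\cX_\Omega$ be its preimage in $\cX_{\emptyset\emptyset}$. Let $\fq\subset\fg$ be an equivariant subbundle on $\Omega$ that contains both Borel subalgebras. We denote by $\cC(\Omega,\fq)$ the direct image from $\cX_\Omega$ of the Koszul factorization of the sections $Y_0-Y_1\in\fq$ and $X|_\fq\in\fq^\vee$. Here $\fg$ is identified with $\fg^\vee$ by the trace form.

By \eqref{eq:kos}, the unit $\one_I$ has a presentation of this kind along the diagonal of $\Fl_I\times\Fl_I$. Pulling it back gives
\[\cC_I\cong\cC(\Fl\times_{\Fl_I}\Fl,\ \fp_I),\]
where $\fp_I$ is the stabilizer of the common partial flag.

For a word $\bi$, let $\Gamma_\bi$ be the smooth scheme of chains $(F_0,\dots,F_r)$ in which $F_{k-1}$ and $F_k$ agree outside step $i_k$. Let $\fb_k$ be the stabilizer of $F_k$. Let $\fp_k\supset\fb_{k-1},\fb_k$ be the stabilizer of the common steps. We map $\Gamma_\bi$ to $\Fl\times\Fl$ by $(F_0,F_r)$.

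\begin{lemma}\label{lem:word}
\leavevmode
\begin{enumerate}
\item If the letters of $\bi$ are distinct, then $\cC_\bi\cong\cC(\Gamma_\bi,\sum_k\fp_k)$.
\item Let $\bi$ be a reduced word for $w$, and let $\Omega_w\subset\Fl\times\Fl$ be the corresponding orbit. Then $\cC_\bi$ is supported over $\overline{\Omega}_w$. Away from the boundary of $\Omega_w$, it is the structure sheaf of the smooth scheme $Z_w=\{Y_0=Y_1\}\subset\cX_{\Omega_w}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (1) each step of the flag changes at most once, so $\Omega=\Gamma_\bi$ embeds in $\Fl\times\Fl$. In case (2) the image of $\Gamma_\bi$ is $\overline{\Omega}_w$, and the map is an isomorphism over $\Omega=\Omega_w$. In both cases we claim that
\begin{equation}\label{eq:seq}
0\to\bigoplus_{k=1}^{r-1}\fb_k\to\bigoplus_{k=1}^r\fp_k\to\fg
\end{equation}
is exact at every point of $\Omega$. The first map takes successive differences, and the second takes the sum.

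In case (1), the algebras $\fp_1,\dots,\fp_k$ preserve step $i_{k+1}$ of $F_k$, while $\fp_{k+1}$ preserves all its other steps. Hence $(\fp_1+\dots+\fp_k)\cap\fp_{k+1}=\fb_k$, which gives exactness. In case (2) it suffices to consider a chain of coordinate flags, one weight at a time. A reduced gallery crosses each wall at most once. So the indices $k$ for which a given root lies in $\fb_k$ form an initial or a final interval. This gives exactness, and shows that the image is $\fb_0+\fb_r$. In both cases let $\fq$ be the image of \eqref{eq:seq}.

The object $\cC_\bi$ is the direct image of the Koszul factorization over $\Gamma_\bi$ of $s=(Y_{k-1}-Y_k)_k$ and $s'=(X|_{\fp_k})_k$. This factorization is supported where all the $Y_k$ coincide, so we may drop the stability conditions on $Y_1,\dots,Y_{r-1}$. The inclusion $\Lambda\fq^\vee\to\Lambda(\bigoplus\fp_k)^\vee$ defines a map from $\Kos(Y_0-Y_r,X|_\fq)$ to the direct image along these variables.

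Split \eqref{eq:seq} locally. Then $s'$ vanishes on $\bigoplus\fb_k$, and the component of $s$ in $\bigoplus\fb_k$ is a system of fibre coordinates. So our map is an isomorphism. In case (2), the section $Y_0-Y_r$ of $\fb_0+\fb_r$ is transversal to zero, and \eqref{eq:kos} applies.
\end{proof}

If $|i-j|>1$, then both orders of the two letters give the same $\Omega$ and $\fq$ as $\cC_{\{i,j\}}$. This proves part (2) of Proposition~\ref{prop:MOY}.

\subsection{Three strands}
\begin{proof}[Proof of Proposition~\ref{prop:MOY}(3)]
Consider the projection
\[\phi\colon Z'=\tg\times_{\tg_j}\tg\longrightarrow Z=\tg_i\times_{\tg_{\{i,j\}}}\tg_i.\]
Over each $G$-orbit of pairs of flags, these schemes are vector bundles whose fibre is the Lie algebra of the stabilizer. So they have the expected relative dimension $n^2$, and both fibre products are Tor-independent. We have $\cC_i\star\cC_j\star\cC_i=(\pi\times\pi)^*(\pi\times\pi)_*\cC_j$ for $\pi\colon\tg\to\tg_i$. Hence it suffices to prove
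\[\mathrm{R}\phi_*\cO_{Z'}\cong\cO_Z\oplus q^2\cO_\Delta.\]

Let $E$ be the subquotient of rank three. After dualizing $E$ if necessary, $Z$ parametrizes invariant lines $\ell,\ell'\subset E$, and $Z'$ parametrizes in addition an invariant plane $H$ containing both. Let $u_1,u_2,z$ be the eigenvalues of $Y$ on $\ell$, $H/\ell$ and $\ell'$. The map $\ell'\to H/\ell$ commutes with $Y$, so it is killed by $z-u_2$. Hence the ideal of $\Delta=\{\ell=\ell'\}\subset Z$ kills $z-u_2$, and we get a map
\[(1,\ z-u_2)\colon\cO_Z\oplus q^2\cO_\Delta\to\mathrm{R}\phi_*\cO_{Z'}.\]

Off $\Delta$ we have $H=\ell+\ell'$, so the cone of this map is supported on $\Delta$. The cone therefore vanishes if its direct image under the first projection $Z\to\tg_i$ does. By Lemma~\ref{lem:push} and base change, the direct image of $\cO_Z$ has basis $1,z,z^2$, and that of $\cO_{Z'}$ has basis $1,z,u_2,u_2z$. Since $z^2=u_2z+u_1z-u_1u_2$, the elements $1,z,z^2,z-u_2$ also form a basis of the latter.
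\end{proof}

\section{Purity}\label{sec:pure}

\begin{theorem}\label{thm:pure}
If $\cF,\cG\in\MF_{IJ}$ are webs, then $\Hom^m(\cF,\cG\ot\Lambda^k\cV^\vee)=0$ for all $k$ and all $m\neq0$.
\end{theorem}

Call an object $\cF\in\MF_{II}$ \emph{pure} if $\Hom^m(\one_I,\cF\ot\Lambda^k\cV^\vee)=0$ for all $k$ and all $m\ne0$. By \eqref{eq:adj}, we have to show that every web in $\MF_{II}$ is pure.

\subsection{A tower of projective bundles}\label{sec:tower}

\begin{lemma}\label{lem:tower}
The objects $\cC_I$ are pure. So are the objects $\cC_\bi$ for words with distinct letters.
\end{lemma}
\begin{proof}
Write the object as $\cC(\Omega,\fq)$. In both cases $\Omega$ contains the diagonal of $\Fl\times\Fl$, with normal bundle $\fq/\fb$. Along the diagonal put $\fm=\fq^\perp\subset\fn$. Then $\fm$ consists of the $X\in\fn$ whose action on each $T_j$ factors through $T_j\to T_{h(j)}$, where $h$ is nondecreasing and $0\le h(j)<j$. For $\cC_I$, the number $h(j)$ is the largest integer less than $j$ that is not in $I$. For $\cC_\bi$, it is $j-2$ if $j-1$ is a letter, and $j-1$ otherwise.

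By \eqref{eq:kos} we have $\cC(\Omega,\fq)\doteq\cO_Z\ot\det\fq^\vee[\operatorname{rk}\fq]$, where $Z=\{X|_\fq=0\}\subset\cX_\Omega$. Inside $\cX_\Omega$, the scheme $Z$ meets $\Delta(M)$ transversally in $M_n=\{X\in\fm\}\subset M$. The normal bundle of $M_n$ in $Z$ is an extension of $\fq/\fb$ by $\fb$. The excess bundle in \eqref{eq:clean} is $\fg/\fq=\fm^\vee$. So the determinants and the shifts by $\operatorname{rk}\fq$ cancel, and by Lemma~\ref{lem:ext} it suffices to show that every
\[\RG\bigl(M_n,\ \Lambda^l\fm^\vee[-l]\ot\Lambda^k\cV^\vee\bigr)\]
is concentrated in degree zero. The coefficients are filtered by shifted line bundles
\begin{equation}\label{eq:lines}
\bigotimes_{j=1}^n\Bigl(L_j^{-\varepsilon_j}\ot\bigotimes_{i\in S_j}L_iL_j^{-1}[-1]\Bigr),\qquad \varepsilon_j\in\{0,1\},\quad S_j\subset\{1,\dots,h(j)\}.
\end{equation}

Let $M_j$ be the analogue of $M_n$ in rank $j$, so that $M_0=\operatorname{Spec}\kk$. Put $h=h(j)$, and let $y_j$ be the coordinate on $\mathbb{A}^1$. On $M_{j-1}\times\mathbb{A}^1$ consider the map
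\[(X,\ Y-y_j,\ v)\colon\ T_h[-2]\oplus T_{j-1}\oplus\cO\longrightarrow T_{j-1},\]
where we omit $q$-shifts. It is onto by stability. Its kernel $\mathcal{R}$ has rank $h+1$, and $\det\mathcal{R}\doteq\det T_h[-2h]$.

For a point of $M_j$, the same formula presents $T_j$ as a quotient of this direct sum, and hence $L_j$ as a quotient of $\mathcal{R}$. Conversely, a line quotient of $\mathcal{R}$ defines $T_j$ together with $X,Y,v$. This triple is stable: the submodule generated by $v$ surjects onto $T_{j-1}$, so it contains the images of $X$ and $Y-y_j$. Thus $\rho\colon M_j\to M_{j-1}\times\mathbb{A}^1$ is the bundle of line quotients of $\mathcal{R}$, with $\cO(1)=L_j$. Therefore
\[\rho_*\cO=\cO,\qquad \rho_*L_j^{-m}=0\quad(1\le m\le h),\qquad \rho_*L_j^{-h-1}=\det\mathcal{R}^{\vee}[-h]\doteq\det T_h^{\vee}[h].\]

Push \eqref{eq:lines} down the tower, starting from $j=n$. At step $j$, the factors with smaller index are pulled back from $M_{j-1}$. The $j$-th factor has zero direct image unless it equals $\cO$ or $\det T_h\ot L_j^{-h-1}[-h]$. In both of these cases its direct image is $\doteq\cO$. So the final result is either zero or a $q$-shift of $R$ in degree zero.
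\end{proof}

\subsection{Induction on words}
Let $\tau$ exchange the two flag pairs. Since $\Delta^!\doteq\Delta^*[-n^2]$, base change gives
\[\RHom\bigl(\one_I,(\cF\star\cG)\ot\Lambda^k\cV^\vee\bigr)\doteq\RG\bigl(\cX_{IJ},\cF\ot\tau^*\cG\ot\Lambda^k\cV^\vee\bigr)[-n^2]\]
for webs $\cF\in\MF_{IJ}$ and $\cG\in\MF_{JI}$. The right side is symmetric in $\cF$ and $\cG$. Hence $\cF\star\cG$ is pure if and only if $\cG\star\cF$ is.

\begin{lemma}\label{lem:words}
Every $\cC_\bi$ is pure.
\end{lemma}
\begin{proof}
Assume the lemma for words shorter than $\bi$. By Proposition~\ref{prop:MOY} and the symmetry above, purity of $\cC_\bi$ is unchanged by braid moves and by cyclic rotation of $\bi$. It also holds if $\bi$ has two equal adjacent letters. So it holds for nonreduced words, and for a reduced word it depends only on the permutation $w$.

By a theorem of Geck and Pfeiffer \cite[Theorem 1.1]{GP}, we can pass from $w$ to an element of minimal length in its conjugacy class by steps $w\mapsto sws$, with $s$ simple, that do not increase length. If $sws\ne w$ in such a step, then some reduced word for $w$ begins or ends with $s$. Rotating it gives a word of the same length for $sws$. We thus reach either a nonreduced word or a reduced word of an element of minimal length. In $S_n$ the latter has distinct letters, and Lemma~\ref{lem:tower} applies.
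\end{proof}

\subsection{General webs}\label{sec:webs}
\begin{proof}[Proof of Theorem~\ref{thm:pure}]
Let $\bi$ be a reduced word for the longest element $w_I\in S_I$. Put $B_I=R\ot_{R^I}R=\sB(\cC_I)$ and $B_\bi=\sB(\cC_\bi)$. We first recall why the map $B_I\to B_\bi$, $f\ot g\mapsto f\ot1\ot\dots\ot1\ot g$, splits over $\kk$. Using Demazure operators, define a left $R$-linear form on $B_\bi$ by
\[\lambda(f_0\ot\dots\ot f_r)=f_0\,\partial_{i_1}\bigl(f_1\,\partial_{i_2}(\cdots\partial_{i_r}f_r)\bigr).\]
It restricts to the Frobenius form $1\ot\partial_{w_I}$ on $B_I$, which is perfect over $\ZZ$. So $b\mapsto\lambda(-\cdot b)$ is a retraction $B_\bi\to\Hom_R(B_I,R)\doteq B_I$.

Now let $\cF,\cG\in\{\cC_I,\cC_\bi\}$. The object $\cF^\dagger\star\cG$ is either given by a word or is a sum of shifts of $\cC_I$, so it is pure. By \eqref{eq:adj} and Corollary~\ref{cor:K}, the functor $\sB$ is fully faithful on these two objects. Hence $\cC_I$ is a summand of $\cC_\bi$. By Lemma~\ref{lem:words}, every convolution of objects $\cC_I$ is pure.

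Finally, take any web in $\MF_{II}$. Insert $\cE_{J\emptyset}\star\cE_{\emptyset J}$ at each intermediate label $J$ and at both ends. This replaces the web by a nonzero sum of its $q$-shifts. After one rotation the result is a convolution of objects $\cC_J$, so it is pure.
\end{proof}

\section{Construction of the equivalence}\label{sec:equiv}

\subsection{Extension to complexes}\label{sec:ext}
Let $\MF^\flat_{IJ}$ consist of the summands of finite sums of $q$-shifts of webs. By Theorem~\ref{thm:pure} and Corollary~\ref{cor:K}, the functors
\[\sB\colon\MF^\flat_{IJ}\to\SB_{IJ}\]
are equivalences, and they are compatible with products. To extend the inverse functors to complexes we need convolution at the chain level.

Choose a finite invariant affine cover of each $\cX_J$, and let $\check{C}_J$ be the \v{C}ech resolution of its structure sheaf. For flat factorizations put
\[\cF\circledast\cG=p_{02*}\bigl(p_{01}^*\cF\ot p_1^*\check{C}_J\ot p_{12}^*\cG\bigr),\]
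with all functors underived. Since the stack $(\fg\times V)/G$ has affine diagonal, every term is a direct image along a flat affine map. So $\cF\circledast\cG$ is flat and represents $\cF\star\cG$. Moreover, any bracketing of an iterated product is canonically the direct image of one tensor product on $\cX_{I_0\dots I_m}$. Thus $\circledast$ is associative and satisfies the pentagon axiom.

Now invert, in the $\infty$-categorical sense, the maps that become invertible in $\mathrm{D}(\cX_{IJ},W)$. This localization commutes with finite products \cite[\S4.1.7]{Lur}. We obtain a stable $\infty$-category $\mathcal{D}$ with homotopy category $\prod_{I,J}\mathrm{D}(\cX_{IJ},W)$. It carries an associative, a priori nonunital, product that is exact in each variable.

We use the following universal property \cite[\S3.4]{LMRSW}. The forgetful functor from small idempotent complete stable $\infty$-categories to small idempotent complete additive ones has a symmetric monoidal left adjoint. On an ordinary additive category, this adjoint gives the $\infty$-category of bounded complexes up to homotopy.

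By Theorem~\ref{thm:pure}, the full subcategory of $\mathcal{D}$ on $\prod\MF^\flat_{IJ}$ has discrete mapping spaces. So it is the ordinary category $\prod\SB_{IJ}$, with its usual product. The universal property now gives exact functors
\[\Psi\colon\Ho(\SB_{IJ})\to\MF_{IJ}\]
that extend $\sB^{-1}$ and respect products and associativity. They send $R^I$ to $\one_I$. They are fully faithful, because $\Hom^m$ between webs vanishes for $m\ne0$. Their images are closed under summands, because their sources are idempotent complete.

\subsection{Rouquier complexes and line bundles}\label{sec:Rou}
The object $\cC_j$ is given by the structure sheaf of $St_j=\tg\times_{\tg_j}\tg$. We mark the data of the second flag by primes. On $St_j$ consider the natural map $\gamma\colon L'_{j+1}\to L_j$ and the function $f=y'_{j+1}-y_j$. We have $f\gamma=0$, and $\gamma=0$ is the equation of the diagonal.

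Near the diagonal, write $Y$ on the rank two subquotient as $\left(\begin{smallmatrix}y_j&0\\c&y_{j+1}\end{smallmatrix}\right)$, and let $L'_{j+1}$ be spanned by $(\gamma,1)$. Then $St_j$ is the hypersurface $\gamma f=0$, where $f=c\gamma+y_{j+1}-y_j$. Putting $\mathcal{S}_j=\cO_{St_j}/(f)$, we get exact sequences
\[0\to q^2\one\xrightarrow{f}\cC_j\to\mathcal{S}_j\to0,\qquad 0\to L_j^{-1}L'_{j+1}\ot\mathcal{S}_j\xrightarrow{\gamma}\cC_j\to\one\to0.\]
We normalize the crossings of \cite{BR,OR16} by
\[\Phi(\sigma_j^{-1})=q^{-1}\mathcal{S}_j,\qquad \Phi(\sigma_j)=q^{-1}L_j^{-1}L'_{j+1}\ot\mathcal{S}_j,\]
and we extend $\Phi$ to braids by convolution. The functor $\sB$ sends the maps $q^2\one\to\cC_j$ and $\cC_j\to\one$ to the differentials of the Rouquier complexes. Hence $\Psi(\Phi_R(\beta))\cong\Phi(\beta)$.

\begin{lemma}\label{lem:JM}
The objects $\cL_j=\Delta_*L_j$ satisfy
\[\cL_1\cong\one,\qquad \cL_{j+1}\cong\Phi(\sigma_j)\star\cL_j\star\Phi(\sigma_j).\]
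In particular $\cL_j^{\pm1}$ lies in the image of $\Psi$, and $\Delta_*\det T_k\cong\Psi(\FT_k)$.
\end{lemma}
\begin{proof}
Differentiating $W$ with respect to $Y_0$ shows that $X\in\fn$ on the critical locus. There $L_1=T_1$ is a quotient module of $V$, so it is generated by $v$. By (F2), the map $v\colon\one\to\cL_1$ is an isomorphism. The second formula is a rearrangement of $\Phi(\sigma_j)=\cL_j^{-1}\star\Phi(\sigma_j)^{-1}\star\cL_{j+1}$. Finally, $\FT_k$ is the product of the first $k$ Jucys--Murphy braids.
\end{proof}

\subsection{Generation}
\begin{proposition}\label{prop:gen}
The functors $\Psi$ are essentially surjective.
\end{proposition}
\begin{proof}
First let $I=J=\emptyset$, and let $\mathcal{H}$ be the image of $\Psi$. By Lemma~\ref{lem:JM}, it is stable under tensoring with all $L_j^{\pm1}$ and $(L_j')^{\pm1}$. Hence it is stable under all powers of an ample line bundle $L$.

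List the permutations $w_1,w_2,\dots$ by nondecreasing length. Let $\cX_{\le i}$ be the preimage of the closed set $\Omega_{w_1}\cup\dots\cup\Omega_{w_i}$. We show by induction that $\mathcal{H}$ contains every object $\cF$ supported on $\cX_{\le i}$. For $i=0$ there is nothing to prove.

By (F2), the restriction of $\cF$ to the complement of $\cX_{\le i-1}$ is supported on the smooth scheme $Z_{w_i}$, on which $W$ vanishes. So this restriction lies in the category generated by the sheaves $\cO_{Z_{w_i}}\ot L^m$. By Lemma~\ref{lem:word}(2), these sheaves are the restrictions of the objects $\cC_\bi\ot L^m\in\mathcal{H}$, where $\bi$ is a reduced word for $w_i$. By (F3), $\cF$ lies in the category generated by these objects and by objects supported on $\cX_{\le i-1}$. Hence $\cF\in\mathcal{H}$.

For general $I$ and $J$, Lemma~\ref{lem:push} shows that any $\cF\in\MF_{IJ}$ is a summand of
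\[(\pi\times\pi)_*(\pi\times\pi)^*\cF=\cE_{I\emptyset}\star(\pi\times\pi)^*\cF\star\cE_{\emptyset J}.\]
This object is in the image by the first case.
\end{proof}

For $\kk=\CC$, the classes of Bott--Samelson bimodules generate the Grothendieck group of $\Ho(\SB_n)$ \cite{Soe}. Their images are coherent factorizations. A dense triangulated subcategory with full Grothendieck group is the whole category \cite{Th}. So every object of $\MF_n^{\st}$ is isomorphic to a coherent factorization, as promised in Section~\ref{sec:defMF}.

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem~\ref{thm:cat}]
By Section~\ref{sec:ext} and Proposition~\ref{prop:gen}, the functors $\Psi$ are equivalences. An equivalence of monoidal categories that respects products and associativity also respects the unit constraints. This proves (1). Part (2) holds by construction, and part (3) was proved in Section~\ref{sec:Rou}.

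For (4), consider two exact functors from bounded complexes over $\SB_{II}$ to the derived $\infty$-category of graded $\kk$-modules:
\[C\mapsto\Ext^k_{R^I\ot R^I}(R^I,C^\bullet),\qquad C\mapsto q^{-2k}\RHom(\one_I,\Psi(C)\ot\Lambda^k\cV^\vee).\]
On $\SB_{II}$ both take values in degree zero, by Theorem~\ref{thm:pure}. They are naturally isomorphic there, by Corollary~\ref{cor:K}. By the universal property they are isomorphic on all complexes.
\end{proof}

\section{Applications and further directions}\label{sec:app}

\subsection{Flattening}
Let $\kk=\CC$. The category $\MF_n$ of $G$-equivariant factorizations of $W$ on $\fg\times\tg\times\tg$ is a model of the coherent affine Hecke category. A functor from the affine to the finite Hecke category was conjectured, in the diagrammatic setting, by Elias \cite{El}. Tolmachov \cite{Tol} constructed a partial version on perfect complexes over the Steinberg variety.

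\begin{corollary}
There is an exact monoidal functor $\MF_n\to\Ho(\SB_n)$ that sends the crossings to Rouquier complexes and the objects $\Delta_*L_j$ to the complexes of the Jucys--Murphy braids.
\end{corollary}
\begin{proof}
Pull back to $\cX_{\emptyset\emptyset}$ and apply $\Psi^{-1}$. As observed in \cite{OR16}, the pull-back is monoidal. Indeed, the tensor product in the convolution is supported on $Y_0=Y_1=Y_2$, where the middle stability condition is automatic.
\end{proof}

\subsection{The flag Hilbert scheme}
Let $\FH_n^{\mathrm{free}}=\{X\in\fn\}\subset M$. The flag Hilbert scheme $\FH_n$ is the zero locus of the section $[X,Y]$ of $\fn$ on it. The sheaf $\cO_{\FH_n^{\mathrm{dg}}}$ is the Koszul complex of this section. This is the dg scheme $\FH_n^{\mathrm{dg}}(\CC)$ of \cite{GNR}, with the letters $X$ and $Y$ exchanged.

\begin{proof}[Proof of Theorem~\ref{thm:GNR}(1) and (2)]
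Put $\iota^*=\Psi^{-1}\Delta_*$ and $\iota_*=\Delta^!\Psi$. The formula $\Delta_*E\star\cF=p_0^*E\ot\cF$ gives both monoidality and the projection formula. On the critical locus of $W$ we have $X\in\fn$ and $[X,Y_0]=0$, which gives the support condition. The other two formulas in (1) are Lemma~\ref{lem:JM} and Theorem~\ref{thm:cat}(4).

For (2) we use a curved form of Kashiwara's proof of the Hochschild--Kostant--Rosenberg theorem \cite[Chapter 5]{KS}. Let $\mathcal{I}$ be the ideal of $\Delta(M)$ and put $N=\mathcal{I}/\mathcal{I}^2$. Let $\theta\in\Gamma(N)$ be the class of $W$. The first projection gives a splitting $\cO/\mathcal{I}^2=\cO_M\oplus N$. On $P_j=\Lambda^jN\oplus\Lambda^{j+1}N$, $j\ge0$, define
\begin{gather*}
\eta\cdot(\omega,\omega')=(0,\eta\wedge\omega)\quad\text{for }\eta\in N,\qquad \delta(\omega,\omega')=(0,\omega)\quad\text{for }j\ge1,\\
\epsilon(\omega,\omega')=(j+1)(\theta\wedge\omega,\ -\theta\wedge\omega').
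\end{gather*}
The maps $\delta$ and $\epsilon$ are linear over $\cO/\mathcal{I}^2$, and they satisfy $\epsilon^2=0$ and $\delta\epsilon+\epsilon\delta=W$. The complex $(P,\delta)$ resolves $\cO_\Delta$.

Choose a bounded locally free resolution $P'\to P$ over $\cO[\epsilon]$, as in Lemma~\ref{lem:ext}. Comparison with a local Koszul resolution shows that $P'/\mathcal{I}P'\to P/\mathcal{I}P$ induces multiplication by $j!$ on $H_j=\Lambda^jN$. In characteristic zero this is a quasi-isomorphism. After rescaling the terms we get $\Delta^*\one\cong(\bigoplus\Lambda^jN[j],\theta\wedge)$. Hence $\Delta^!\one=\Delta^*\one\ot\det N^\vee[-n^2]$ is the Koszul complex of $\theta$.

The bundle $N^\vee$ is an extension of $\fg/\fb$ by $\fb$. The restriction of $\theta$ to $\fb$ is, up to sign, the regular section $X|_\fb$, which cuts out $\FH_n^{\mathrm{free}}$. The induced section of $(\fg/\fb)^\vee=\fn$ is $\pm[X,Y]$. Therefore $\Delta^!\one\cong\cO_{\FH_n^{\mathrm{dg}}}$.
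\end{proof}

In particular, in characteristic zero we obtain the formula that \cite{GNR} derived from their conjecture. For all integers $a_1,\dots,a_n$,
\[\HHH^k\Bigl(\prod_j\FT_j^{a_j}\Bigr)\cong q^{-2k}H^*\Bigl(\FH_n^{\mathrm{dg}},\ \bigotimes_j(\det T_j)^{a_j}\ot\Lambda^kT_n^\vee\Bigr).\]

\subsection{The obstruction to monoidality}
The following argument is elementary and independent of the rest of the paper.

\begin{proof}[Proof of Theorem~\ref{thm:GNR}(3)]
In a symmetric monoidal category, an endomorphism of the unit acts on every object in the same way from the left and from the right. Suppose that a functor as in (3) exists. Since it is full and monoidal, the left and right actions of $y_1$ agree on each object of its essential image. Since it is also exact, this image contains the cone of every homogeneous map $\FT_2^2\to R$. We exhibit such a cone on which the two actions differ.

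Write $B=B_1$ and $y_i'=1\ot y_i$. Let $\mu\colon B\to R$ be the multiplication, and put
\[a=y_1-y_1',\qquad b=y_1-y_2'=y_1'-y_2,\qquad \alpha=y_1-y_2=\mu(b).\]
Then $B=R[y_1']/(ab)$, and the annihilator of $a$ in $B$ is $Rb$. Omitting $q$-shifts, the standard two-strand computation \cite{Kh} gives
\[\FT_2^2=\Phi_R(\sigma_1^4)\simeq\bigl[B\xrightarrow{a}B\xrightarrow{b}B\xrightarrow{a}B\xrightarrow{\mu}R\bigr].\]
Applying $\mu$ to the leftmost term defines a chain map to $R$. Its cone is
\[D=\bigl[B\xrightarrow{(a,\mu)}B\oplus R\xrightarrow{(b,0)}B\xrightarrow{a}B\xrightarrow{\mu}R\bigr].\]

Suppose that multiplication by $a$ is null-homotopic on $D$. Let $h_1\colon B\to B$ and $h_2\colon R\to B$ be the components of the homotopy from the second term to the first. Let $h_3\colon B\to R$ be its component from the third term to the summand $R$ of the second. On the first term, and on the component $B\to R$ within the second term, the homotopy equation reads
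\[a\,h_1(1)+h_2(1)=a,\qquad \mu(h_1(1))+\alpha\,h_3(1)=0.\]

The element $h_2(1)$ is killed by $a$, so it equals $rb$ for some $r\in R$. Applying $\mu$ to the first equation gives $r\alpha=0$, so $r=0$. Then $h_1(1)-1$ is killed by $a$, and hence $\mu(h_1(1))\equiv1$ modulo $\alpha$. This contradicts the second equation.
\end{proof}

\subsection{Open questions}
Theorem~\ref{thm:GNR} does not decide whether perfect complexes on $\FH_n^{\mathrm{dg}}$ embed in $\Ho(\SB_n)$ by a functor that is not monoidal. For complexes restricted from $M$, parts (1) and (2) identify the morphism spaces, but not their composition. We also do not address the second conjecture of \cite{OR20}, which compares dualizable homology with $y$-ified homology.

\end{document}
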